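\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^n}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathrm{II}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator*{\esssup}{ess\,sup}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
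\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prelim}[theorem]{Preliminaries}

\begin{document}

\title[Surface tension from molecular attraction]{Surface tension from molecular
attraction: The short-range limit of Laplace's liquid in motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an incompressible liquid whose parts attract each other through a radial pair
potential of short range. We prove that its weak solutions converge to the two-phase
Navier--Stokes flow with surface tension and equal viscosities and, for vanishing viscosity
and ambient density, to the free boundary Euler flow of a capillary drop, as long as the
limit is smooth. No convergence of energies at positive times is assumed. We also determine
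the optimal rate, which in two and three dimensions is caused by a Willmore force.
\end{abstract}
\subjclass[2020]{35R35, 76D45, 76B45, 49Q20}
\keywords{Capillarity, nonlocal perimeter, sharp interface limit, relative energy}

\maketitle

\section{Introduction}

The cohesive energy
\begin{equation}\label{eq:P}
  P_J(a)\coloneqq\iint J(x-y)\,a(x)\,(1-a(y))\dd y\dd x
\end{equation}
of a liquid with volume fraction $a$ and attractive pair potential $-2J$ is the classical
explanation of surface tension. Laplace \cite{Laplace} found in 1806 that such an attraction,
if it acts only over very small distances, produces a pressure jump proportional to the mean
curvature of the surface of a liquid at rest. The history of this theory is told by Rowlinson
and Widom \cite{RW}.

The static part of Laplace's argument is by now rigorous. The convergence of $P_J$ to a
multiple of the perimeter for concentrating kernels is due to Bourgain, Brezis and Mironescu
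\cite{BBM} and D\'avila \cite{Davila}. We refer to Alberti and Bellettini \cite{AB} for diffuse
profiles, to Maz\'on, Rossi and Toledo \cite{MRT} for the associated curvature, and to Maggi and
Valdinoci \cite{MV} for nonlocal capillarity problems. Particular kernels give the heat
content energy of Esedo\=glu and Otto \cite{EO} and the gradient-free perimeter of Amstutz
and Van Goethem \cite{AVG}.

\medskip
The Young--Laplace law, however, is also imposed on fluids in motion. If the liquid has
density $1$ and is surrounded by a fluid of density $\hat\varrho\ge0$, Laplace's hypothesis leads to
\begin{equation}\label{eq:model}
\begin{aligned}
  \partial_t a+u\cdot\nabla a&=0,\qquad \dv u=0,\qquad \hat\rho=a+\hat\varrho(1-a),\\
  \partial_t(\hat\rho u)+\dv(\hat\rho u\otimes u)-\hat\mu\Delta u+\nabla q&=2a\,\nabla J*a .
\end{aligned}
\end{equation}
This system contains no surface tension. One expects that for kernels of short range its
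solutions are close to a flow with a sharp interface $\Gamma(t)=\partial\Omega(t)$ that moves with the
fluid and satisfies
\begin{equation}\label{eq:limit}
\begin{aligned}
  \rho(\partial_tv+v\cdot\nabla v)-\mu\Delta v+\nabla p&=0,\qquad\dv v=0&&\text{off }\Gamma(t),\\
  [\![\mu(\nabla v+\nabla v^T)-p\,\mathrm{Id}]\!]N&=\sigma HN&&\text{on }\Gamma(t),
\end{aligned}
\end{equation}
where $[\![\cdot]\!]$ is the outer minus the inner trace. This expectation underlies the
pairwise force methods for multiphase flow, see Tartakovsky and Panchenko \cite{TP}. Howard and
Tartakovsky \cite{HT} proposed a continuum model of the type \eqref{eq:model}, with an
additional repulsive core. They checked the Young--Laplace law for drops at rest and compared
moving drops with \eqref{eq:limit} numerically. To our knowledge the passage from
\eqref{eq:model} to \eqref{eq:limit} has not been proved for any kernel.

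The difficulty is that $P_J$ is concave and does not bound any derivative of $a$, and that $a$ is
merely transported. Nothing regularizes the interface, and energy might be stored in fine
folds. For gradient flows of the heat content, Laux and Otto \cite{LO} and Jacobs, Kim and
M\'esz\'aros \cite{JKM} exclude such a loss by assuming convergence of the energies.

\medskip
More is known for phase field models with a gradient energy. Fischer and Hensel \cite{FH}
introduced a relative entropy for \eqref{eq:limit} and proved weak--strong uniqueness.
Hensel and Liu \cite{HL} applied it to the Navier--Stokes/Allen--Cahn system with constant
mobility; for recent results on this system see Abels, Fei, Liu and Moser \cite{AFLM} and Liu
and Tonegawa \cite{LT}. The closest earlier result is that of Abels, Fischer and Moser
\cite{AFM}. For interface width $\eps$, mobility $\eps^\beta$ with $0<\beta<2$, and equal densities and
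viscosities they obtain \eqref{eq:limit} with an error bound that is at best $\eps^{2/3}$.
Some mobility is needed in these models: if it is too small, the flow stretches the transition
layer and the surface force is in general not the expected one \cite{Abels,AL}.

\medskip
In this paper we justify the limit for Laplace's model, which has no mobility at all.
Theorem \ref{thm:main} bounds the distance between any weak solution of \eqref{eq:model} and a
smooth solution of \eqref{eq:limit} by an explicit moment of $J$. It holds in every dimension,
for every radially nonincreasing kernel in $W^{1,1}$, and with a constant that does not depend
on the kernel. The limit may be a viscous two-phase flow with any density ratio, or an inviscid
drop in vacuum with vorticity. For kernels of range $\eps$ convergence only requires the surface
tension to be finite. The error is $O(\eps^2)$ for Yukawa, Gaussian and compactly supported
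kernels and $O(\eps^2|\log\eps|)$ for van der Waals forces. Theorem \ref{thm:sharp} shows that these
rates are optimal. We do not treat walls, repulsive cores, viscous limits with two different
viscosities, or times beyond the first singularity.

For the proof we follow the relative energy strategy of \cite{FH}, but calibrate pairs of
points instead of normal vectors. Such calibrations were introduced for nonlocal minimal
surfaces by Cabr\'e \cite{Cabre} and Pagliari \cite{Pagliari}. We show that one calibration
splits both the energy and the stress exactly into a linear part and a defect, and that the
defect of the energy controls that of the stress. Together with a weak norm of the
interface error, it also controls the weighted volume error. This last estimate makes the
inviscid case accessible, where the velocity error has no trace on the interface.

\begin{prelim}
Let $n\ge2$ and $\T=\R^n/\mathbb Z^n$. Functions on $\T$ are identified with periodic
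functions on $\R^n$. Integrals without a domain are taken over $\T$, except that $z$ and $y$
range over $\R^n$; this applies in particular to \eqref{eq:P} and to convolutions.
We write $\|\cdot\|_p$ for $L^p$-norms, $\omega_k$ for the volume of the unit ball in $\R^k$, and we set
\[
  \alpha\coloneqq\frac{\omega_{n-1}}{n+1},\qquad
  \|g\|_*\coloneqq\sup\Big\{\int g\psi:\ \|\psi\|_\infty+\Lip\psi\le1\Big\}.
\]
A smooth boundary $\Sigma$ has outer normal $N$, second fundamental form $\FF=\nabla_\Sigma N$ and mean
curvature $H=\tr\FF$. For a divergence-free field $\varphi$ the first variation of $P_J$ is
\begin{equation}\label{eq:S}
\begin{aligned}
  S_J(a;\varphi)&\coloneqq\iint\nabla J(x-y)\cdot(\varphi(x)-\varphi(y))\,a(x)(1-a(y))\dd y\dd x\\
  &=-2\int a\,\varphi\cdot\nabla J*a .
\end{aligned}
\end{equation}
The constants $c,C>0$ and those in Landau symbols depend only on the limit flow and its
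parameters, unless indicated otherwise. They never depend on $J$, $a$ or $t$.
\end{prelim}

\begin{assumption}[on the kernel]\label{ass:J}
The function $J\in W^{1,1}(\R^n)$ is nonnegative, radial and nonincreasing in $|z|$. Hence
$J=\int_0^\infty\chi_{B_r}\dd\nu(r)$ with $\mathrm d\nu=-J'(r)\dd r\ge0$. For a fixed surface tension $\sigma>0$ we put
\[
  \sigma_J\coloneqq\frac12\int_{B_1}J(z)|z_1|\dd z,\qquad
  \delta=\delta(J)\coloneqq|\sigma_J-\sigma|+\int J(z)\min\{|z|^3,1\}\dd z .
\]
The short-range limit is the limit $\delta\to0$.
\end{assumption}

\begin{assumption}[on the limit flow]\label{ass:flow}
Let $(\Omega(t))_{t\in[0,T]}$ be a smooth family of open subsets of $\T$ with smooth nonempty boundaries
$\Gamma(t)$ and characteristic function $\chi$. Let $v:[0,T]\times\T\to\R^n$ be continuous,
divergence-free and smooth up to the interface in both phases. Assume $D_t\chi=0$, where
$D_t\coloneqq\partial_t+v\cdot\nabla$, and set $\rho=\chi+\varrho(1-\chi)$. We consider two cases.
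\begin{itemize}
\item[(V)] \emph{Viscous two-phase flow.} We have $\mu>0$, $\varrho\ge0$, and \eqref{eq:limit} holds.
\item[(I)] \emph{Inviscid drop.} We have $\mu=\varrho=0$, and $D_tv+\nabla p=0$ in $\Omega(t)$, $p=\sigma H$ on $\Gamma(t)$.
\end{itemize}
In both cases every divergence-free $\varphi\in H^1(\T;\R^n)$ satisfies
\begin{equation}\label{eq:weaklimit}
  \int\rho D_tv\cdot\varphi+\mu\int\nabla v:\nabla\varphi=-\sigma\int_\Gamma H\varphi\cdot N\dd\Ha .
\end{equation}
We fix a smooth function $\pi$ on $[0,T]\times\T$ with $\pi=\sigma H$ on $\Gamma(t)$. In case (I) we take for $\pi$ an
extension of $p$.

For the local existence theory see \cite{PS} for (V) and \cite{CS} for (I). In case (I) the field
$v$ is an arbitrary extension outside the drop. If the complement of the drop is connected, one is obtained by
solving the Stokes system there.
\end{assumption}

\section{One interaction radius: The nonlocal curvature}

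By Assumption \ref{ass:J} every kernel is a superposition of indicators of balls, so we
first consider a single ball. For a smooth open set $E$ with boundary $\Sigma$, a point $x\in\Sigma$ and a
Lipschitz divergence-free field $\varphi$ let
\begin{align*}
  h_r(x)&\coloneqq\int_{B_r(x)}(1-2\chi_E)\dd y,\\
  k_r(x)&\coloneqq-\int_{\partial B_r(x)}\frac{y-x}{r}\cdot(\varphi(y)-\varphi(x))\,(1-2\chi_E(y))\dd\Ha(y).
\end{align*}
We further define
\[
  \cL\varphi\coloneqq-N\cdot\Delta_\Sigma\varphi-2\,\FF:\nabla_\Sigma\varphi,\qquad
  \cQ\coloneqq\Delta_\Sigma H+\frac23\tr\FF^3-\frac16H^3 .
\]
If $\Sigma$ moves with velocity $\varphi$, then $\cL\varphi$ is the material derivative of $H$, see \cite{SZ}. This
follows from $H=\dv_\Sigma N$, since the material derivative of $N$ is $-(\nabla_\Sigma\varphi)^TN$.
The first term of \eqref{eq:hr} below is well known, see \cite{HuT}.

\begin{lemma}[Expansion for small radii]\label{lem:ball}
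If $\varphi|_\Sigma$ is smooth, then as $r\to0$
\begin{align}
  h_r&=\alpha r^{n+1}H+\frac{\alpha}{4(n+3)}r^{n+3}\cQ+O(r^{n+4}),\label{eq:hr}\\
  k_r&=\alpha r^{n+1}\cL\varphi+O(r^{n+3}).\label{eq:kr}
\end{align}
The remainders are uniform under uniform bounds for the local graph representations of $\Sigma$ and for
the derivatives of $\varphi|_\Sigma$.
\end{lemma}

\begin{proof}
Let $x=0$ and $E=\{y_n<f(y')\}$ near $0$, with $f(0)=0$ and $\nabla f(0)=0$. Denote by $f_i$ the
homogeneous Taylor term of $f$ of degree $i$, so that $f_2(y')=-\frac12\FF(y',y')$. In the direction
$\theta\in S^{n-2}$ the surface meets $\partial B_s$ at the latitude $\beta(s,\theta)$ determined by
$s\sin\beta=f(s\theta\cos\beta)$. Thus
$\sin\beta=sf_2+s^2f_3+s^3(f_4-f_2^3)+O(s^4)$, with $f_i=f_i(\theta)$, and
\begin{align*}
  \partial_sh_s&=-2s^{n-1}\int_{S^{n-2}}\int_0^{\sin\beta}(1-\xi^2)^{\frac{n-3}2}\dd\xi\dd\theta\\
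  &=-2s^{n-1}\int_{S^{n-2}}\Big(sf_2+s^2f_3+s^3\Big(f_4-\frac{n+3}6f_2^3\Big)\Big)\dd\theta+O(s^{n+3}).
\end{align*}
The term $f_3$ is odd. The formulas for the moments of the sphere give
\begin{gather*}
  \int_{S^{n-2}}f_2=-\frac{\omega_{n-1}}2H,\qquad
  \int_{S^{n-2}}f_4=\frac\alpha8\Delta^2f(0),\\
  \int_{S^{n-2}}f_2^3=-\frac{\alpha}{8(n+3)}\big(H^3+6H|\FF|^2+8\tr\FF^3\big).
\end{gather*}
Applying the Laplacian at $0$ to $H=-\dv\big(\nabla f/\sqrt{1+|\nabla f|^2}\big)$ we find
$-\Delta^2f(0)=\Delta_\Sigma H+H|\FF|^2+2\tr\FF^3$. Integration in $s$ now yields \eqref{eq:hr}.

The divergence theorem, applied in $B_r$ and in $B_r\cap E$, shows that
\[
  k_r=-2\int_{\Sigma\cap B_r}(\varphi(y)-\varphi(0))\cdot N(y)\dd\Ha(y)=-2\int_{U_r}F\dd y',
\]
where $F(y')=(\varphi(y',f(y'))-\varphi(0))\cdot(-\nabla f(y'),1)$. We have $F(0)=0$ and $\Delta F(0)=-\cL\varphi$.
The set $U_r\subset\R^{n-1}$ is star-shaped with radial function
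$r\cos\beta=r-\frac12r^3f_2(\theta)^2+O(r^4)$. Since $f_2^2$ is even and the linear part of $F$ is odd, the
integral of $F$ over $\{|y'|<r\}\setminus U_r$ is $O(r^{n+3})$. The integral over $\{|y'|<r\}$ equals
$\frac\alpha2r^{n+1}\Delta F(0)+O(r^{n+3})$. This proves \eqref{eq:kr}.
\end{proof}

To superpose these expansions we need the moments of $\nu$.

\begin{lemma}[Moments]\label{lem:moments}
For $0<\ell\le1$ we have
\[
  \int_0^1r^{n+3}\dd\nu\le C\delta,\qquad
  \int_\ell^\infty r^n\dd\nu+\Big|\alpha\int_0^\ell r^{n+1}\dd\nu-\sigma\Big|\le C\ell^{-3}\delta .
\]
\end{lemma}

\begin{proof}
By Fubini's theorem $\sigma_J=\alpha\int_0^\infty\min\{r,1\}^{n+1}\dd\nu$ and
$\int_0^\infty\min\{r^{n+3},r^n\}\dd\nu\le C\delta$. Both estimates follow.
\end{proof}

\section{The calibration and the relative energy estimate}\label{sec:static}

Throughout this section $t\in[0,T]$ is fixed, $\delta\le1$, and $a:\T\to[0,1]$ is an arbitrary Borel
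function. Let $d$ be the signed distance to $\Gamma$, positive in $\Omega$. We put $g\coloneqq a-\chi$ and
\begin{gather*}
  \cF\coloneqq P_J(a)-P_J(\chi)-\int g\pi,\qquad
  \cG\coloneqq S_J(a;v)-S_J(\chi;v)-\int gD_t\pi,\\
  V\coloneqq\int|g||d| .
\end{gather*}
Thus $\cF$ is the relative energy, $\cG$ the relative stress, and $V$ the weighted volume error
of \cite{FH}. Lemma \ref{lem:slice} in the Appendix shows that
\begin{equation}\label{eq:L1}
  \|g\|_1^2\le CV .
\end{equation}
We want to bound $\cG$ and $V$ by $\cF$, up to terms of lower order.

\subsection{Construction of the calibration}
Choose $r_0\in(0,\frac1{20})$ such that $d$ is smooth on $\{|d|\le5r_0\}$ for all times. Let $\eta$ be a Lipschitz
nonincreasing function of $|d|$ with $\eta=1$ on $\{|d|\le r_0\}$ and $\eta=0$ on $\{|d|\ge2r_0\}$.
Fix $\lambda\in(0,r_0)$, depending only on the limit flow, so small that Lemma \ref{lem:ball} applies for
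$r\le\lambda$ to all sets $\{d>s\}$ with $|s|\le2r_0$, and that the requirements in Appendix \ref{app:scales} are met.
We define
\[
  \zeta(x,y)\coloneqq\max\{\eta(x),\eta(y)\}\sgn(d(x)-d(y)),\qquad m\coloneqq1-\zeta\in[0,2].
\]
The function $\zeta$ is antisymmetric, and
\begin{equation}\label{eq:calibrated}
  m(x,y)=0\quad\text{if }d(x)\ge0\ge d(y),\ d(x)\ne d(y)\text{ and }|x-y|\le\lambda .
\end{equation}
The defect of $a$ is measured by
\begin{gather*}
  b(x,y)\coloneqq m(x,y)\,a(x)(1-a(y))\ge0,\\
  R(r)\coloneqq\iint_{|x-y|<r}b\dd y\dd x,\qquad \cR\coloneqq\int_0^\lambda R(r)\dd\nu(r).
\end{gather*}
We write $R'(r)=\int_{\T}\int_{\partial B_r(x)}b\dd\Ha(y)\dd x$. The next lemma is the reason why no condition
beyond monotonicity is needed for $J$. It is proved in Appendix \ref{app:scales}.

\begin{lemma}[Comparison of scales]\label{lem:scales}
For $0<r\le\ell\le\lambda$ we have
\[
  R(\ell)\le C\Big(\frac\ell r\Big)^{n+1}R(r),\qquad rR'(r)\le CR(r).
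\]
\end{lemma}

We can now linearize the energy and the stress at $\chi$.

\begin{lemma}[Splitting]\label{lem:split}
We have
\begin{equation}\label{eq:split}
  |\cF-\cR|\le C(V+\delta^2),\qquad|\cG|\le C(\cR+V+\delta^2).
\end{equation}
For every smooth divergence-free field $\varphi$ there is a constant $C_\varphi$ with
\begin{equation}\label{eq:splitphi}
  |S_J(a;\varphi)-S_J(\chi;\varphi)|\le C_\varphi(\cR+\|g\|_1).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be either $v$ or a smooth divergence-free field; constants may depend on it.
Set $j\coloneqq\int_0^\lambda\chi_{B_r}\dd\nu(r)$. Lemma \ref{lem:moments} gives $\|J-j\|_{W^{1,1}(\R^n)}\le C\delta$. Moreover,
\[
  |a(x)(1-a(y))-\chi(x)(1-\chi(y))|\le|g(x)|+|g(y)| .
\]
Replacing $J$ by $j$ therefore changes $P_J(a)-P_J(\chi)$ and $S_J(a;\varphi)-S_J(\chi;\varphi)$ by at most $C\delta\|g\|_1$.

Let $\kappa(x,y)$ be one of the symmetric kernels $j(x-y)$ and
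$\nabla j(x-y)\cdot(\varphi(x)-\varphi(y))$. We insert $1=m+\zeta$ and use
$\iint\kappa\zeta\,a(x)a(y)=0$. This yields
\[
  \iint\kappa\,a(x)(1-a(y))=\iint\kappa b+\int a(x)\int\kappa(x,y)\zeta(x,y)\dd y\dd x .
\]
For $a=\chi$ the first term on the right vanishes by \eqref{eq:calibrated}. Denoting the inner integral
by $h(x)$ for the first kernel and by $k(x)$ for the second, we arrive at the identities
\begin{equation}\label{eq:exact}
\begin{aligned}
  P_j(a)-P_j(\chi)&=\cR+\int gh,\\
  S_j(a;\varphi)-S_j(\chi;\varphi)&=\iint\nabla j(x-y)\cdot(\varphi(x)-\varphi(y))\,b+\int gk .
\end{aligned}
\end{equation}
By Lemma \ref{lem:scales} the last double integral is bounded in absolute value by
\[
  \Lip\varphi\int_0^\lambda rR'(r)\dd\nu(r)\le C\cR .
\]

It remains to study $h$ and $k$. For $|d(x)|\le2r_0$ let $h^0(x)$ and $k^0(x)$ be the corresponding integrals with
$\sgn(d(x)-d(y))$ in place of $\zeta$. With $E=\{d>d(x)\}$ we have
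$h^0=\int_0^\lambda h_r\dd\nu$ and $k^0=\int_0^\lambda k_r\dd\nu$. The restrictions of $\varphi$ to the level sets of $d$
are uniformly smooth. Lemmas \ref{lem:ball} and \ref{lem:moments} thus give
\begin{equation}\label{eq:h0}
  h^0=\sigma H+O(\delta),\qquad k^0=\sigma\cL\varphi+O(\delta),
\end{equation}
where $H$ and $\cL$ refer to the level set through $x$. Next,
$|\zeta(x,y)-\eta(x)\sgn(d(x)-d(y))|\le C|x-y|$. Hence on all of $\T$
\[
  |h-\eta h^0|+|k-\eta k^0|\le C\int_0^\lambda r^{n+1}\dd\nu\le C .
\]
So $h$ and $k$ are bounded, and \eqref{eq:splitphi} follows.

Now let $\varphi=v$. On $\{|d|\le r_0\}$ we have $h=h^0$ and $k=k^0$. The functions $H$ and $\cL v$ in
\eqref{eq:h0} are Lipschitz there. Indeed, they are smooth up to $\Gamma$ on either side, and $\cL v$ is continuous
across $\Gamma$ because it contains only tangential derivatives of $v$. On $\Gamma$ we have $\sigma H=\pi$, and hence
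$\sigma\cL v=D_t\pi$, as $\Gamma$ moves with $v$. Together with the boundedness of $h$ and $k$ this shows
\[
  |h-\pi|+|k-D_t\pi|\le C(|d|+\delta)\quad\text{on }\T .
\]
We insert this in \eqref{eq:exact}. Since $\delta\|g\|_1\le C(V+\delta^2)$ by \eqref{eq:L1}, we obtain \eqref{eq:split}.
\end{proof}

\subsection{Coercivity}
The term $V$ in \eqref{eq:split} is of the same order as $\cR$. It can be absorbed at the cost of a weak norm.

\begin{lemma}[Control of the volume error]\label{lem:volume}
For every $\ell\in(0,\lambda]$ there are $\delta_\ell,C_\ell>0$ such that $\delta\le\delta_\ell$ implies
\[
  V\le C\ell\,\cR+C_\ell\|g\|_*^2 ,
\]
where $C$ does not depend on $\ell$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:moments} we have $\alpha\int_0^\ell r^{n+1}\dd\nu\ge\sigma/2$ if $\delta$ is small. Integrating the first inequality of
Lemma \ref{lem:scales}, multiplied by $r^{n+1}$, against $\nu$ we get
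\begin{equation}\label{eq:Rell}
  R(\ell)\le C\ell^{n+1}\cR .
\end{equation}
Choose a radial $\vartheta\in C_c^\infty(B_\ell)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $B_{\ell/2}$. We expand
\[
  a(x)(1-a(y))=\chi(x)(1-\chi(y))+g(x)(1-\chi(y))-\chi(x)g(y)-g(x)g(y).
\]
By \eqref{eq:calibrated}, the antisymmetry of $\zeta$, and the signs $g\le0$ in $\Omega$, $g\ge0$ in $\Omega^c$,
\begin{align*}
  R(\ell)\ge\iint\vartheta(x-y)\,b
  ={}&\int_{\Omega^c}|g(x)|\int_{\Omega^c}\vartheta(x-y)\,m(x,y)\dd y\dd x\\
  &+\int_\Omega|g(y)|\int_\Omega\vartheta(x-y)\,m(x,y)\dd x\dd y-\int g\,\vartheta*g .
\end{align*}
Here the outer integrals are taken over one period. The last term is bounded by $C_\ell\|g\|_*^2$.

Let $-3r_0\le d(x)<0$. Then $m(x,y)\ge1$ whenever $d(x)<d(y)<0$. Each level set $\{d=s\}$ with
$|s-d(x)|\le\ell/4$ has area at least $c\ell^{n-1}$ in $B_{\ell/2}(x)$. By the coarea formula the first inner
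integral is at least $c\ell^{n-1}\min\{|d(x)|,\ell\}\ge c\ell^n|d(x)|$. If $d(x)<-3r_0$, then $m(x,\cdot)=1$ on
$B_\ell(x)$ and the same bound holds. In the same way, using the points $x$ with $0<d(x)<d(y)$, the
second inner integral is at least $c\ell^n|d(y)|$. Hence $c\ell^nV\le R(\ell)+C_\ell\|g\|_*^2$, and
\eqref{eq:Rell} concludes the proof.
\end{proof}

\begin{proposition}[Relative energy estimate]\label{pro:garding}
There are $\delta_0,\Lambda>0$, depending only on the limit flow, such that for $\delta\le\delta_0$
\[
  \tfrac12\cR+V\le\cF+\Lambda\big(\|g\|_*^2+\delta^2\big).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:split} we have $\cR+V\le\cF+C_1(V+\delta^2)$. Apply Lemma \ref{lem:volume} with a fixed $\ell$ for which $C_1C\ell\le\frac12$.
\end{proof}

\section{Convergence towards the two-phase flow and the capillary drop}

We work with solutions of Leray--Lions type and allow all $\hat\mu,\hat\varrho\ge0$.

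\begin{definition}[Weak solutions]\label{def:weak}
A weak solution of \eqref{eq:model} with data $(a_0,u_0)$ consists of a measurable function
$a:(0,T)\times\T\to[0,1]$ and a divergence-free $u\in L^2((0,T)\times\T;\R^n)$ with
$\sqrt{\hat\rho}\,u\in L^\infty(0,T;L^2)$, and $\nabla u\in L^2((0,T)\times\T)$ if $\hat\mu>0$. For almost every $t$ we require
\begin{align}
  \Big[\int a\psi\Big]_0^t&=\int_0^t\!\!\int a(\partial_t\psi+u\cdot\nabla\psi),\label{eq:wa}\\
  \Big[\int\hat\rho u\cdot\varphi\Big]_0^t&=\int_0^t\Big(\int\hat\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)
   -\hat\mu\int\nabla u:\nabla\varphi-S_J(a;\varphi)\Big)\label{eq:wu}
\end{align}
for all Lipschitz functions $\psi$ and all Lipschitz divergence-free fields $\varphi$ on $[0,T]\times\T$, as well as
\begin{equation}\label{eq:we}
  \Big[\frac12\int\hat\rho|u|^2+P_J(a)\Big]_0^t+\hat\mu\int_0^t\!\!\int|\nabla u|^2\le0 .
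\end{equation}
\end{definition}

\begin{remark}
The cohesive force is bounded by $2\|\nabla J\|_1\,a$ and is continuous under strong convergence of $a$.
For $\hat\mu>0$ it is therefore a term of lower order in the construction of global weak solutions in
\cite[Chapter 2]{Lions}. We will not use any particular construction, since the results below hold for every weak solution.
\end{remark}

With $\chi_0=\chi(0)$ and $v_0=v(0)$, we measure the initial error and the error on $[0,T]$ by
\begin{align*}
  e_0&\coloneqq\frac12\int\hat\rho_0|u_0-v_0|^2+|P_J(a_0)-P_J(\chi_0)|+\|a_0-\chi_0\|_1,\\
  \Err^2&\coloneqq\esssup_{0<t<T}\Big(\int\hat\rho|u-v|^2+\|a-\chi\|_1^2\Big)+\hat\mu\int_0^T\!\!\int|\nabla(u-v)|^2 .
\end{align*}
No preparation of the data is necessary: the choice $(a_0,u_0)=(\chi_0,v_0)$ gives $e_0=0$.

\begin{theorem}[Convergence towards the flow with surface tension]\label{thm:main}
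Let a limit flow as in Assumption \ref{ass:flow} be given. In case \textup{(V)} let $\hat\mu=\mu$ and $\hat\varrho=\varrho$, and in
case \textup{(I)} let $\hat\mu,\hat\varrho\in[0,1]$ be arbitrary. There are $c_0,C>0$, depending only on the limit flow, with the
following property. If $J$ satisfies Assumption \ref{ass:J} and $(a,u)$ is a weak solution of \eqref{eq:model} with
$\delta+e_0\le c_0$, then
\begin{equation}\label{eq:main}
  \Err^2+\esssup_{0<t<T}\cR\le C\big(e_0+\delta^2+|\hat\mu-\mu|+|\hat\varrho-\varrho|\big).
\end{equation}
\end{theorem}

\begin{proof}
Let $c_0\le\min\{\delta_0,\frac12|\Omega(0)|\}$. We write $w\coloneqq u-v$, $\cK\coloneqq\frac12\int\hat\rho|w|^2$ and
$\gamma\coloneqq|\hat\mu-\mu|+|\hat\varrho-\varrho|$, and evaluate the quantities of Section \ref{sec:static} at $a(t)$.

\medskip
We first derive the evolution of the relative energy. As $u$ is divergence-free, \eqref{eq:wa} also holds for $\hat\rho$.
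We test this equation with $\frac12|v|^2$, test \eqref{eq:wu} with $v$, and combine the results with \eqref{eq:we}. This gives
\begin{multline*}
  \big[\cK+P_J(a)\big]_0^t+\hat\mu\int_0^t\!\!\int|\nabla w|^2\\
  \le\int_0^t\Big(S_J(a;v)-\int\hat\rho w\cdot(D_tv+w\cdot\nabla v)-\hat\mu\int\nabla v:\nabla w\Big).
\end{multline*}
Since $\chi$ is transported by the measure preserving flow of $v$, we have
$[P_J(\chi)]_0^t=\int_0^tS_J(\chi;v)$. The transport equations for $a$ and $\chi$ also give, for Lipschitz $\psi$,
\begin{equation}\label{eq:gpsi}
  \Big[\int g\psi\Big]_0^t=\int_0^t\!\!\int\big(gD_t\psi+a\,w\cdot\nabla\psi\big).
\end{equation}
We choose $\psi=\pi$ and subtract both identities. It follows that
\begin{equation}\label{eq:relative}
  \big[\cK+\cF\big]_0^t+\hat\mu\int_0^t\!\!\int|\nabla w|^2\le\int_0^t\big(C\cK+\cG+I\big),
\end{equation}
where
\[
  I\coloneqq-\int\hat\rho\,w\cdot D_tv-\int a\,w\cdot\nabla\pi-\hat\mu\int\nabla v:\nabla w .
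\]

\medskip
Next we claim that
\begin{equation}\label{eq:I}
  I\le\frac{\hat\mu}2\int|\nabla w|^2+C(\cK+V+\gamma).
\end{equation}
In case (V) we use \eqref{eq:weaklimit} with $\varphi=w$. Its right-hand side equals $-\int\chi w\cdot\nabla\pi$, and
$\hat\rho-\rho=(1-\varrho)g$. Therefore Lemma \ref{lem:slice} yields
\[
  I=-\int g\,w\cdot\big((1-\varrho)D_tv+\nabla\pi\big)\le C\sqrt V\,\|w\|_{H^1}.
\]
Conservation of mass gives $\int a\ge\frac12|\Omega(0)|$. Hence Poincar\'e's inequality implies
$\|w\|_{H^1}^2\le C(\|\nabla w\|_2^2+\int a|w|^2)$. As $a\le\hat\rho$, Young's inequality proves \eqref{eq:I}.

In case (I) we put $Z\coloneqq D_tv+\nabla\pi$. The field $D_tv$ is continuous across $\Gamma$, because $v$ is continuous and $D_t$ is tangential to
the space-time interface. So $Z$ is Lipschitz. It vanishes in $\Omega$, whence $|Z|\le C|d|(1-\chi)$ and $\int a|Z|^2\le CV$. Now
\[
  I=-\int a\,w\cdot Z-\hat\varrho\int(1-a)\,w\cdot D_tv-\hat\mu\int\nabla v:\nabla w ,
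\]
and Young's inequality, applied to each term, again gives \eqref{eq:I}.

\medskip
It remains to estimate the weak norm of $g$. Let $X_s$ be the flow of $v$. If $\|\psi_0\|_\infty+\Lip\psi_0\le1$, then
$\psi(s,\cdot)\coloneqq\psi_0\circ X_t\circ X_s^{-1}$ is uniformly Lipschitz and has vanishing material derivative. From \eqref{eq:gpsi} and
$\int a|w|\le\sqrt{2\cK}$ we infer
\begin{equation}\label{eq:weaknorm}
  \|g(t)\|_*^2\le Ce_0+C\int_0^t\cK .
\end{equation}
We now bound $\cF(t)$ in \eqref{eq:relative} from below by Proposition \ref{pro:garding} and \eqref{eq:weaknorm}, and
estimate the right-hand side by \eqref{eq:split} and \eqref{eq:I}. Since $\cK(0)+\cF(0)\le Ce_0$, the bounded function
$\mathcal E\coloneqq\cK+\cR+V$ satisfies
\[
  \mathcal E(t)+\hat\mu\int_0^t\!\!\int|\nabla w|^2\le C(e_0+\delta^2+\gamma)+C\int_0^t\mathcal E
\]
for almost every $t$. Gronwall's lemma and \eqref{eq:L1} prove \eqref{eq:main}.
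\end{proof}

\begin{corollary}[Kernels of range $\eps$]\label{cor:eps}
Let $K\in W^{1,1}(\R^n)$ be nonnegative, radial and nonincreasing, and assume $\sigma=\frac12\int K(z)|z_1|\dd z\in(0,\infty)$. For
$J=\eps^{-n-1}K(\cdot/\eps)$ consider weak solutions with data $(\chi_0,v_0)$ and parameters as in Theorem \ref{thm:main}.
Then $\Err\to0$ as $\eps\to0$, $\hat\mu\to\mu$ and $\hat\varrho\to\varrho$, in any order. For $\hat\mu=\mu$, $\hat\varrho=\varrho$ and small $\eps$,
\[
  \Err\le C\int K(z)|z|\min\{\eps^2|z|^2,1\}\dd z .
\]
The right-hand side is $O(\eps^2)$ if $\int K|z|^3\dd z<\infty$. It is $O(\eps^2|\log\eps|)$ for the van der Waals kernel
$K=(1+|z|^2)^{-3}$ in $\R^3$.
\end{corollary}

\begin{proof}
By a change of variables $\delta$ is at most twice the displayed integral, which tends to zero by dominated convergence.
\end{proof}

\section{Optimality of the rate: The Willmore correction}

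The second term in \eqref{eq:hr} is a force that the limit equation does not contain. We have
\[
  \cQ=\Delta_\Gamma H+H|\FF|^2-\tfrac12H^3\qquad\text{for }n=2,3,
\]
which is the $L^2$-gradient of $-\frac12\int_\Gamma H^2$. Second order terms in the expansion of nonlocal energies have been studied in the
static setting, see for example \cite{CNP,MNS}. Here this term determines the error of the dynamics.

\begin{theorem}[Lower bound for the error]\label{thm:sharp}
Assume that $\cQ$ is not constant on some component of $\Gamma(0)$. Consider a sequence of kernels $J$ as in Assumption \ref{ass:J} such that
\begin{equation}\label{eq:tau}
  \tau\coloneqq\int_{B_1}J|z|^3\dd z\to0,\qquad|\sigma_J-\sigma|+\int J\min\{|z|^4,1\}\dd z=o(\tau),
\end{equation}
and corresponding weak solutions with $\hat\mu=\mu$, $\hat\varrho=\varrho$ and data $(\chi_0,v_0)$. Then
\[
  0<\liminf\frac{\Err}\tau\le\limsup\frac{\Err}\tau<\infty .
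\]
\end{theorem}

Condition \eqref{eq:tau} holds in the two examples of Corollary \ref{cor:eps}, where $\tau$ is of order $\eps^2$ and $\eps^2|\log\eps|$, respectively. For
$n=2,3$ these rates are thus attained unless every component of $\Gamma(0)$ is a critical point of the Willmore energy under a volume constraint.

\begin{proof}
We have $\delta\le C\tau$, so Theorem \ref{thm:main} gives $\Err\le C\tau$ and $\cR\le C\tau^2$. Suppose that $\Err=o(\tau)$ along a subsequence.

Let $\varphi$ be smooth, divergence-free and compactly supported in $(0,T)\times\T$. We subtract \eqref{eq:weaklimit}, integrated by parts in space-time, from
\eqref{eq:wu}. The differences $\hat\rho u-\rho v$, $\hat\rho u\otimes u-\rho v\otimes v$ and $\mu\nabla(u-v)$ are $O(\Err)$ in $L^1((0,T)\times\T)$. Together with
\eqref{eq:splitphi} this gives
\begin{equation}\label{eq:residual}
  \int_0^T\Big(S_J(\chi;\varphi)-\sigma\int_\Gamma H\varphi\cdot N\dd\Ha\Big)\dd t=O(\Err+\tau^2)=o(\tau),
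\end{equation}
with constants depending on $\varphi$. By \eqref{eq:S} and $\int_\Gamma\varphi\cdot N\dd\Ha=0$,
\[
  S_J(\chi;\varphi)=\int_\Gamma h_J\,\varphi\cdot N\dd\Ha,\qquad h_J\coloneqq J*(1-2\chi)=\int_0^\infty h_r\dd\nu(r).
\]
We use \eqref{eq:hr} for $r\le\lambda$ and $|h_r|\le Cr^n$ for $r>\lambda$. By Fubini's theorem
$\tau=\frac{n\omega_n}{n+3}\int_0^\infty\min\{r,1\}^{n+3}\dd\nu$, and \eqref{eq:tau} implies $\int_0^\infty\min\{r^{n+4},r^n\}\dd\nu=o(\tau)$. Hence
\[
  h_J=\sigma H+\frac{\alpha}{4n\omega_n}\,\tau\,\cQ+o(\tau)\quad\text{uniformly on }\Gamma(t),\ t\in[0,T].
\]
Dividing \eqref{eq:residual} by $\tau$ we obtain $\int_0^T\int_\Gamma\cQ\,\varphi\cdot N\dd\Ha\dd t=0$. By continuity in time,
$\int_{\Gamma(0)}\cQ\,\varphi\cdot N\dd\Ha=0$ for every smooth divergence-free $\varphi$ on $\T$.

Every smooth function with mean zero on a component of $\Gamma(0)$ is the normal trace of such a field, supported near this component. Indeed, its
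product with the area form is exact, and we can extend and cut off a primitive. Hence $\cQ$ is constant on each component, a contradiction.
\end{proof}

\appendix

\section{A slicing lemma}

The following argument is taken from \cite{FH}.

\begin{lemma}\label{lem:slice}
If $|g|\le1$ and $V=\int|g||d|$, then $\int|g||w|\le C\sqrt V\,\|w\|_{H^1}$ for all $w\in H^1(\T)$. In particular $\|g\|_1\le C\sqrt V$.
\end{lemma}

\begin{proof}
On $\{|d|\ge r_0\}$ we use $|g|^2\le|g||d|/r_0$ and the Cauchy--Schwarz inequality. On each normal segment, parametrized by $s\in(-r_0,r_0)$, we have
\[
  \Big(\int|g|\dd s\Big)^2\le4\int|g||s|\dd s,\qquad\sup_s|w|^2\le C\int\big(|w|^2+|\partial_sw|^2\big)\dd s .
\]
Integration over $\Gamma$ and the Cauchy--Schwarz inequality give the claim.
\end{proof}

\section{Comparison of scales}\label{app:scales}

Subdividing segments in order to compare nonlocal energies at different scales is a known device, see
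\cite{BBM,EO}. For the defect $b$ the subdivision has to respect the order of the level sets of $d$.

By compactness there is $L\ge1$ with the following property for all sufficiently small $\lambda$. For every $t$ and every point $x_*$ there is an open set
$U\supset B_{3\lambda}(x_*)$ and an $L$-bi-Lipschitz map $\Phi$ of $U$ onto a convex set, whose last component $\phi$ satisfies $|\nabla\phi|=1$ and $|\nabla^2\phi|\le L$, and
\[
  \text{either }\phi=d\text{ on }U\quad\text{or}\quad\eta=0\text{ on }U .
\]
If $|d(x_*)|\le3r_0$ we complete $d$ by tangential coordinates, and otherwise we take the identity. We require $L\lambda$ to be smaller than a dimensional constant.
Finitely many of the balls $B_\lambda(x_*)$ cover $\T$, so it suffices to estimate the part of $R(\ell)$ and $R'(r)$ where $x$ lies in one of them.

\begin{lemma}[Monotone chains]\label{lem:chain}
Let $x=x_0,x_1,\dots,x_M=y$ be points in $U$ such that $|x-y|\le\lambda$ and $i\mapsto\phi(x_i)$ is monotone. Then
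\[
  b(x,y)\le2\sum_{i=1}^Mb(x_{i-1},x_i).
\]
\end{lemma}

\begin{proof}
For $s_0,s_1,s_2\in[0,1]$ we have
\[
  s_0(1-s_1)+s_1(1-s_2)-s_0(1-s_2)=s_1(1-s_0)(1-s_2)+(1-s_1)s_0s_2\ge0 .
\]
So $a(x)(1-a(y))$ obeys the triangle inequality, and it suffices to show $m(x,y)\le2m(x_{i-1},x_i)$.
This is clear if $\eta=0$ on $U$. Let $\phi=d$. If $d(x)\le d(y)$, then $m(x_{i-1},x_i)\ge1$, while $m\le2$. If $d(x)>d(y)$ and $0$ lies between these values, then $m(x,y)=0$ by
\eqref{eq:calibrated}. In the remaining case all $d(x_i)$ have the same sign. Then $\eta(x_i)\le\max\{\eta(x),\eta(y)\}$ for all $i$, and therefore
$m(x_{i-1},x_i)\ge1-\max\{\eta(x),\eta(y)\}=m(x,y)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:scales}]
Choose an integer $M$ with $L^2\ell/r<M\le(L^2+1)\ell/r$. For $|x-y|<\ell$ let
\[
  x_i\coloneqq\Phi^{-1}\big(\Phi(x)+\tfrac iM(\Phi(y)-\Phi(x))\big).
\]
Then $\phi(x_i)$ is monotone in $i$, and $|x_{i-1}-x_i|<r$. In the chart the map $(x,y)\mapsto(x_{i-1},x_i)$ is linear with determinant $M^{-n}$. Integrating the inequality of Lemma
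\ref{lem:chain} we get $R(\ell)\le CM^{n+1}R(r)$. This is the first claim.

For the second claim we use two elementary facts. Both hold because $|\nabla\phi|=1$ and $r|\nabla^2\phi|$ is small. First,
\begin{equation}\label{eq:band}
  \Ha\big(\{y\in\partial B_r(x):|\phi(y)-\phi(x)|\le s\}\big)\le Csr^{n-2}\quad\text{for all }s>0 .
\end{equation}
Indeed, $\theta\mapsto(\phi(x+r\theta)-\phi(x))/r$ is $C^1$-close to $\nabla\phi(x)\cdot\theta$ on the unit sphere. Where its absolute value is at most $\frac12$, its derivative along the meridians is
therefore bounded from below. In particular $\phi(x)\ne\phi(y)$ for almost all pairs with $|x-y|=r$.
Second, for such a pair let $A_{xy}$ be the set of points $\xi\in B_{r/2}(\frac{x+y}2)$ for which $\phi(\xi)$ lies in the middle third of the interval between $\phi(x)$ and $\phi(y)$. All values in this
middle third differ from $\phi(\frac{x+y}2)$ by at most $r/6+Lr^2\le r/4$. The coarea formula thus gives
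\begin{equation}\label{eq:middle}
  |A_{xy}|\ge cr^{n-1}|\phi(x)-\phi(y)| .
\end{equation}
Lemma \ref{lem:chain} with $M=2$ shows that
\[
  b(x,y)\le\frac2{|A_{xy}|}\int_{A_{xy}}\big(b(x,\xi)+b(\xi,y)\big)\dd\xi .
\]
We integrate over $x$ and $y\in\partial B_r(x)$ and consider the term $b(x,\xi)$. Fix $x$ and $\xi$ and put $s=|\phi(\xi)-\phi(x)|$. If $\xi\in A_{xy}$, then $|x-\xi|<r$ and
$s\le|\phi(y)-\phi(x)|\le3s$. By \eqref{eq:band} and \eqref{eq:middle},
\[
  \int_{\{y\in\partial B_r(x)\,:\,\xi\in A_{xy}\}}\frac{\mathrm d\Ha(y)}{|A_{xy}|}\le\frac{Csr^{n-2}}{r^{n-1}s}=\frac Cr .
\]
This term therefore contributes at most $CR(r)/r$. The term $b(\xi,y)$ is treated in the same way, with the roles of $x$ and $y$ exchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abels} H.~Abels, (Non-)convergence of solutions of the convective Allen--Cahn equation, \emph{Partial Differ. Equ. Appl.} 3 (2022).

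\bibitem{AFLM} H.~Abels, M.~Fei, Y.~Liu, M.~Moser, Higher order convergence for the sharp interface limit of 3D Navier--Stokes/Allen--Cahn systems, arXiv:2606.30532.

\bibitem{AFM} H.~Abels, J.~Fischer, M.~Moser, Approximation of classical two-phase flows of viscous incompressible fluids by a Navier--Stokes/Allen--Cahn system, \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{AL} H.~Abels, D.~Lengeler, On sharp interface limits for diffuse interface models for two-phase flows, \emph{Interfaces Free Bound.} 16 (2014).

\bibitem{AB} G.~Alberti, G.~Bellettini, A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies, \emph{European J. Appl. Math.} 9 (1998).

\bibitem{AVG} S.~Amstutz, N.~Van Goethem, Topology optimization methods with gradient-free perimeter approximation, \emph{Interfaces Free Bound.} 14 (2012).

\bibitem{BBM} J.~Bourgain, H.~Brezis, P.~Mironescu, Another look at Sobolev spaces, in \emph{Optimal Control and Partial Differential Equations}, IOS Press, 2001.

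\bibitem{Cabre} X.~Cabr\'e, Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory, \emph{Ann. Mat. Pura Appl.} 199 (2020).

\bibitem{CNP} A.~Chambolle, M.~Novaga, V.~Pagliari, On the convergence rate of some nonlocal energies, \emph{Nonlinear Anal.} 200 (2020).

\bibitem{CS} D.~Coutand, S.~Shkoller, Well-posedness of the free-surface incompressible Euler equations with or without surface tension, \emph{J. Amer. Math. Soc.} 20 (2007).

\bibitem{Davila} J.~D\'avila, On an open question about functions of bounded variation, \emph{Calc. Var. Partial Differential Equations} 15 (2002).

\bibitem{EO} S.~Esedo\=glu, F.~Otto, Threshold dynamics for networks with arbitrary surface tensions, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem{FH} J.~Fischer, S.~Hensel, Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020).

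\bibitem{HL} S.~Hensel, Y.~Liu, The sharp interface limit of a Navier--Stokes/Allen--Cahn system with constant mobility: convergence rates by a relative energy approach, \emph{SIAM J. Math. Anal.} 55 (2023).

\bibitem{HT} A.~A.~Howard, A.~M.~Tartakovsky, Non-local model for surface tension in fluid-fluid simulations, \emph{J. Comput. Phys.} 421 (2020).

\bibitem{HuT} D.~Hulin, M.~Troyanov, Mean curvature and asymptotic volume of small balls, \emph{Amer. Math. Monthly} 110 (2003).

\bibitem{JKM} M.~Jacobs, I.~Kim, A.~R.~M\'esz\'aros, Weak solutions to the Muskat problem with surface tension via optimal transport, \emph{Arch. Ration. Mech. Anal.} 239 (2021).

\bibitem{Laplace} P.-S.~Laplace, \emph{Trait\'e de m\'ecanique c\'eleste, Suppl\'ement au dixi\`eme livre: Sur l'action capillaire}, Courcier, Paris, 1806.

\bibitem{LO} T.~Laux, F.~Otto, Convergence of the thresholding scheme for multi-phase mean-curvature flow, \emph{Calc. Var. Partial Differential Equations} 55 (2016).

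\bibitem{Lions} P.-L.~Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~1: Incompressible Models}, Oxford University Press, 1996.

\bibitem{LT} Y.~Liu, Y.~Tonegawa, The sharp interface limit of the two-dimensional Navier--Stokes/Allen--Cahn system as a Brakke flow, arXiv:2611.04631.

\bibitem{MV} F.~Maggi, E.~Valdinoci, Capillarity problems with nonlocal surface tension energies, \emph{Comm. Partial Differential Equations} 42 (2017).

\bibitem{MRT} J.~M.~Maz\'on, J.~D.~Rossi, J.~Toledo, Nonlocal perimeter, curvature and minimal surfaces for measurable sets, \emph{J. Anal. Math.} 138 (2019).

\bibitem{MNS} C.~B.~Muratov, M.~Novaga, T.~M.~Simon, Euler's elastica functional as a large mass limit of a two-dimensional non-local isoperimetric problem, preprint.

\bibitem{Pagliari} V.~Pagliari, Halfspaces minimise nonlocal perimeter: a proof via calibrations, \emph{Ann. Mat. Pura Appl.} 199 (2020).

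\bibitem{PS} J.~Pr\"uss, G.~Simonett, \emph{Moving Interfaces and Quasilinear Parabolic Evolution Equations}, Birkh\"auser, 2016.

\bibitem{RW} J.~S.~Rowlinson, B.~Widom, \emph{Molecular Theory of Capillarity}, Clarendon Press, Oxford, 1982.

\bibitem{SZ} J.~Shatah, C.~Zeng, Geometry and a priori estimates for free boundary problems of the Euler equation, \emph{Comm. Pure Appl. Math.} 61 (2008).

\bibitem{TP} A.~M.~Tartakovsky, A.~Panchenko, Pairwise force smoothed particle hydrodynamics model for multiphase flow: surface tension and contact line dynamics, \emph{J. Comput. Phys.} 305 (2016).

\end{thebibliography}

\end{document}
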